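\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\l}{\lambda}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\bS}{\mathbf S}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Ai}{\operatorname{Ai}}

\title[The range of Strichartz estimates]{The range of Strichartz estimates for the wave equation on manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $M$ be a smooth compact Riemannian manifold with boundary, of dimension $n\ge2$, and let $\Delta$ be its Laplace--Beltrami operator with Dirichlet or Neumann conditions. For solutions of
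\begin{equation}\label{wave}
\Box u=\partial_t^2u-\Delta u=0,\qquad u(0)=f,\qquad \partial_tu(0)=g,
\end{equation}
we consider the scale invariant Strichartz estimates
\begin{equation}\label{stz}
\|u\|_{L^p([-1,1];L^q(M))}\le C\bigl(\|f\|_{H^\gamma}+\|g\|_{H^{\gamma-1}}\bigr),
\qquad \gamma=\frac n2-\frac nq-\frac1p .
\end{equation}
Here $H^\gamma$ is the Sobolev scale defined by $\Delta$, $2<p\le\infty$, and $2\le q<\infty$. Set
$$
\nu=\nu(p,q)=\frac{n-1}2\Bigl(\frac12-\frac1q\Bigr)-\frac1p .
$$
The condition $\nu\ge0$ is necessary on every manifold. It is sufficient when there is no boundary \cite{Ka,MSS}, and when the boundary is strictly concave \cite{SS95,Bl}.

For an arbitrary boundary, Burq, Lebeau and Planchon \cite{BLP} derived some of the estimates \eqref{stz} from the spectral cluster bounds of Smith and Sogge \cite{SS07}. Blair, Smith and Sogge \cite{BSS} proved \eqref{stz} for
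$$
\frac1p\le\min\Bigl(\frac{n-1}3,1\Bigr)\Bigl(\frac12-\frac1q\Bigr),
$$
and asked for the sharp range. As far as we know, theirs has remained the best general result.

More is known for strictly convex boundaries, following the work of Ivanovici, Lebeau and Planchon on dispersion \cite{ILP1}. For $n\ge3$ the condition $\nu>(\frac14-\frac1{4n})(\frac12-\frac1q)$ suffices, by Ivanovici, Lascar, Lebeau and Planchon \cite{ILLP} for Dirichlet conditions, and Ivanovici and S\'anchez Sanz \cite{IS} for Neumann conditions. On the two dimensional Friedlander model with Dirichlet conditions, $\nu\ge\frac19(\frac12-\frac1q)$ is sufficient \cite{ILP2} and $\nu\ge\frac1{10}(\frac12-\frac1q)$ is necessary \cite{ILP3}. In dimensions 3 and 4, the best known restriction is Ivanovici's condition $\nu\ge\frac16(\frac14-\frac1q)$, see \cite{Iv,ILP3}.

Our main result makes no assumption on the geometry of the boundary.

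\begin{theorem}\label{main}
Let $M$ be a compact Riemannian manifold with smooth boundary. Suppose that $2<p\le\infty$, $2\le q<\infty$, and
\begin{equation}\label{range}
\begin{cases}
\frac5p+\frac2q<1,& n=2,\\[2pt]
\nu(p,q)>\frac13\bigl(\frac14-\frac1q\bigr)_+,& n\ge3 .
\end{cases}
\end{equation}
Then \eqref{stz} holds, for both Dirichlet and Neumann conditions.
\end{theorem}

If $n\ge5$, or if $n\ge3$ and $q\le4$, condition \eqref{range} is just $\nu>0$. In these cases the boundary causes no loss at all in the open Euclidean range. For $n=2$ it reads $\nu>\frac1{10}(\frac12-\frac1q)$. For $n=4$ it includes every pair with $\gamma=1$ and $p>2$. Duality and the Christ--Kiselev lemma \cite{CK} give the usual inhomogeneous form.

\begin{corollary}
Suppose that $(p,q)$ and $(\tilde p,\tilde q)$ satisfy the hypotheses of Theorem \ref{main}, with $\gamma+\tilde\gamma=1$. Then \eqref{stz} holds for solutions of $\Box u=F$, with $\|F\|_{L^{\tilde p'}L^{\tilde q'}}$ added on the right.
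\end{corollary}

In the other direction we prove the following.

\begin{theorem}\label{counter}
Let $M=[0,1]\times(\R/2\pi\Z)^{n-1}$, with the metric $dx^2+(1+x)^{-1}dy^2$ and either boundary condition. Then \eqref{stz} fails if $n=2$ and $\frac5p+\frac2q>1$, or if $n\ge3$ and $\nu(p,q)<\frac29(\frac14-\frac1q)$.
\end{theorem}

The case $n=2$ is that of \cite{ILP3}, and we include a short proof. For $n=3,4$ the restriction is new.

The two theorems determine, up to its boundary, the set of exponents valid on all manifolds when $n=2$ or $n\ge5$, and in every dimension when $q\le4$. We do not treat the boundary of this set. For $n=3,4$ and $q>4$ we do not reach the sharp range: a gap remains between the constants $\frac13$ and $\frac29$. For instance, when $n=3$ and $q\to\infty$, the threshold for $p$ lies between $\frac94$ and $\frac{12}5$.

The proof has two parts. In \S3 we decompose the solution into pieces living in tubes about geodesics of $\partial M$, at scales dictated by the second fundamental form. That form may change sign or vanish to infinite order, but it is locally close to a polynomial, and this limits the loss to an arbitrarily small power of the angle of the tube. As in \cite{SS07,BSS}, such a loss is recovered from the small frequency support when $\nu>0$. Each piece either extends to an approximate solution on a closed manifold, or sees a uniformly convex boundary.

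In \S\S4--6 we treat the convex tubes, using the phase functions of Melrose and Taylor \cite{MT} and the Poisson summation over gallery modes of \cite{ILLP,ILP2}. The main observation is the following. Consider rays that meet the boundary at angle $\theta$, at moments when their slope is $\rho\le\theta$. Away from conjugate points, the corresponding kernel exceeds the Euclidean one by the factor $\theta/\rho$. However, a ray spends only the fraction $\rho/\theta$ of its time in this state. The two factors cancel exactly at $q=4$.

\subsection*{Notation}
The number $\epsilon>0$ is chosen small in terms of $n,p,q$. Constants $c,C>0$ appearing in exponents do not depend on $\epsilon$. At frequency $\l$, we write $X\lessapprox Y$ for $X\lesssim\l^{C\epsilon}Y$. A term is \emph{negligible} if it is smaller than a sufficiently large fixed negative power of $\l$, relative to the data, and we discard such terms. Each nonstationary phase argument below gains at least $\l^{-c\epsilon}$ per integration by parts, so only finitely many derivatives of any symbol are needed. Unlabelled norms are $L^2$ norms, and $H^j_h$ is the Sobolev space built from $hD$. For the semiclassical calculus we refer to \cite{Zw}.

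\section{Homogeneous Strichartz estimates: first reductions}

The Littlewood--Paley inequality holds on $M$, by the Gaussian heat kernel bounds and \cite{DOS}. It therefore suffices to show that
\begin{equation}\label{dyadic}
\|e^{-it\sqrt{-\Delta}}f\|_{L^p([-1,1];L^q)}\lesssim\l^\gamma\|f\|
\end{equation}
when $f$ has spectrum in $[\l,2\l]$ and $\l$ is large. From now on $q=\infty$ is allowed. Since \eqref{dyadic} holds for $p=\infty$, interpolation and Bernstein's inequality reduce us to pairs satisfying \eqref{range} and
\begin{equation}\label{cases}
n\ge3\ \text{ and }\ p\le q\le7,\qquad\text{or}\qquad n\le3\ \text{ and }\ p<q=\infty .
\end{equation}

Embed $M$ in a closed Riemannian manifold $\widetilde M$, and fix a two-sided collar of $\partial M$. On $\widetilde M$, estimate \eqref{dyadic} holds whenever $p>2$ and $\nu\ge0$ \cite{Ka,MSS}. Together with Duhamel's formula, this handles the part of the solution away from $\partial M$. It also yields the following.

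\begin{lemma}\label{atom}
Let $p>2$ and $\nu\ge0$. Suppose that $w$ is supported in the collar, with frequency $\approx\l$ in $t$ and $O(\l)$ in the directions tangent to $\partial M$. Then for $\l^{-1}\lesssim r\le1$,
$$
\|w\|_{L^pL^q(\R\times\widetilde M)}\lesssim\l^\gamma\bigl(r^{-1/2}\|w\|+r^{1/2}\l^{-1}\|\Box w\|\bigr).
$$
\end{lemma}

\begin{proof}
Write $w=w'+w''$, where $w'$ is the part with spectrum in $[c\l,C\l]$. In each interval of length $r$ choose a time at which the energy of $w'$ is at most its average, and apply \eqref{dyadic} and Duhamel's formula. The results can be summed since $p\ge2$.

By ellipticity, $\|w''\|+\l^{-1}\|\nabla w''\|\lesssim\l^{-2}\|\Box w\|$. Apply a tangential frequency cutoff that reproduces $w$. Bernstein's inequality in $t$ and the tangential variables, and Sobolev embedding in the normal variable, bound the contribution of $w''$ by $\l^{\gamma-3/2}\|\Box w\|$.
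\end{proof}

Multiply the solution by a Schwartz function of $t$ with compactly supported Fourier transform, and write the product as $\int e^{-it\tau}v_\tau\,d\tau$. Then $\tau\approx\l$, each $v=v_\tau$ satisfies the boundary condition, and
$$
\int\cN_0^2\,d\tau\lesssim\|f\|^2,\qquad\text{where}\quad \cN_0=\|v\|+\l^{-1}\|(\Delta+\tau^2)v\| .
$$
The part of $v$ in the collar with tangential frequency above $C\l$ is $O(\l^{-1}\cN_0)$ in $L^2$, by ellipticity. By interpolation it is $O(\l^{j-1/2}\cN_0)$ in every $H^j$, so it is handled by Sobolev embedding. We may thus assume that $v$ is supported in the collar and has tangential frequency $O(\l)$. We also scale the metric so that the second fundamental form satisfies $|\mathrm{II}|\le\frac14$.

\section{Decomposition into tubes}

Fix a large constant $A=A(n)$ and an integer $d\ge2/\epsilon$. We shall choose a large number $Q$, then small numbers $l_*$ and $\ell_0$, in this order, and finally take $\l$ large. We write $o(1)$ for a quantity that can be made as small as we wish by the later choices.

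A \emph{tube} $\cT$ consists of a unit speed geodesic $\mathsf c$ of $\partial M$ and numbers $\ell,\delta$ such that
\begin{equation}\label{tube}
\delta\le\ell\le\min(\ell_0,\delta^{1/d}),\qquad |\kappa|\le2\ \text{ on }[-A,A],
\end{equation}
where $\kappa(s)=2\delta^{-1}\ell\,\mathrm{II}(\dot{\mathsf c},\dot{\mathsf c})(\ell s)$. Since $\kappa^{(j)}=O(\ell)$ for $j\ge d$, all derivatives of $\kappa$ are bounded, and $\kappa$ is within $O(\ell)$ of a polynomial of degree less than $d$.

Write the Fermi coordinates of $\partial M$ along $\mathsf c$ as $(\ell s,\delta\ell z)$, with $z\in\R^{n-2}$, and the signed distance to $\partial M$ as $\delta\ell x$. Put $X=(x,s,z)$, with dual variables $(\xi,\sigma,\zeta)$, and
$$
h=(\tau\delta^2\ell)^{-1},\qquad \mu=\l\delta^2\ell\approx h^{-1}.
$$
We identify a function $v$ near the tube with the function $V$ given by
\begin{equation}\label{ident}
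v=(\delta\ell)^{-(n-1)/2}e^{i\tau\ell s}\,V(X).
\end{equation}
Then $-(\tau\delta)^{-2}(\Delta+\tau^2)$ becomes a semiclassical differential operator $L$. Its lower order terms are $O(h\ell)$, and Taylor expansion of the metric shows that its principal symbol is
\begin{equation}\label{symbol}
H=\xi^2+R,\qquad R=2\sigma+|\zeta|^2+\kappa(s)x+O(\ell).
\end{equation}
The error is a quadratic polynomial in $(\sigma,\zeta)$, independent of $\tau$, whose coefficients are $O(\ell)$ with all derivatives. We set $\alpha=-2\sigma-|\zeta|^2$ and
$$
\cN(V)=\|V\|+h^{-1}\|LV\|\approx\ell^{-1/2}\|v\|+\ell^{1/2}\l^{-1}\|(\Delta+\tau^2)v\| .
$$

We call $V$ \emph{localized} if its support in $X$ and its semiclassical frequencies $(\sigma,\zeta)$ lie in a fixed ball, much smaller than the ball of radius $A$. If $V$ is localized and satisfies the boundary condition, then $\|V\|_{H^2_h}\lesssim\cN(V)$. We call $V$ \emph{non-glancing} if, for some fixed $c>0$, it is microlocally negligible where $x\le c$ and $|\alpha|\le c$. A tube is \emph{convex} if $\kappa=1+o(1)$, and \emph{concave} if $\kappa=-1+o(1)$, with derivatives.

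\begin{proposition}\label{decomp}
There is a family of tubes with $\mu\gtrsim\l^{4\epsilon}$, independent of $\tau$, and a linear decomposition $v=v^0+\sum_\cT v_\cT$ with the following properties.
\begin{enumerate}
\item All terms satisfy the boundary condition. The term $v^0$ is microlocalized away from the glancing set and satisfies the same bounds as $v$.
\item Each $V_\cT$ is localized, and $\sum_\cT\delta^\epsilon\cN(V_\cT)^2\lesssim\cN_0^2$.
\item For each $\cT$, either $V_\cT$ is non-glancing, or $\mu\le\l^{4\epsilon}$, or $\cT$ is convex.
\item For given dyadic sizes of $\ell$ and $\delta$, and fixed $C$, a point of $S^*\partial M$ lies in $O(\delta^{-\epsilon})$ of the sets $\{|s|,|z|,|\zeta|\le C\}$ attached to the tubes.
\end{enumerate}
\end{proposition}

For concave tubes we need a localized energy estimate, of the type studied in \cite{Bl}.

\begin{lemma}\label{morawetz}
Fix a small $\vartheta>0$ and $\chi\in C_c^\infty(-\frac12,\frac12)$. Let $V$ be a localized function on a concave tube, satisfying the boundary condition, and let $U=\Op(\chi(\alpha/\vartheta^2))V$. Then $\|U\|^2_{L^2(x\le\vartheta^2)}\le C\vartheta\,\cN(V)^2$, with $C$ independent of $\vartheta$.
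\end{lemma}

\begin{proof}
Normalize $\cN(V)=1$. Since $R=-\alpha-x+o(1)$, we have $\cN(U)\le C$. Let $\phi_0$ be smooth and nondecreasing, equal to $x$ on $[0,1]$ and constant for $x\ge3$. Put
$$
a=C_0h^{2/3},\qquad G=(x+\vartheta^2)^{-1/2},\qquad \phi=\phi_0(x/a)\,G .
$$
Pair $LU$ with $(2\phi\partial_x+\phi')U$. The only boundary term is $-\frac12h^2\phi''(0)\|U(0)\|^2$, which is nonnegative. Hence
$$
2\int\phi'|hD_xU|^2-\frac{h^2}2\int\phi'''|U|^2+\int\phi|U|^2\le C\bigl(1+\|GhD_xU\|\bigr).
$$
Integration by parts and the equation let us replace $|hD_xU|^2$ by $\overline U(x+\alpha)U$ against either of the weights $G^2$ and $\phi_0(x/a)G^3$, with error $o(1)$. In particular the right side is bounded. Since $2\phi'=2a^{-1}\phi_0'G-\phi_0G^3$ and $|\alpha|\le\vartheta^2/2$, we obtain
$$
\frac2a\int\phi_0'G|hD_xU|^2+\frac{\vartheta^2}2\int\phi_0G^3|U|^2-\frac1{2C_0^3}\int\phi_0'''G|U|^2\le C ,
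$$
where $\phi_0$ and its derivatives are evaluated at $x/a$. For large $C_0$ the second term absorbs the third. The second term then gives the desired bound on $a/2\le x\le\vartheta^2$. The first term and Poincar\'e's inequality give it on $x\le a/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decomp}]
A tangential partition of unity splits $v$ into $v^0$ and finitely many functions localized in tubes with $\ell=\delta=\ell_0$. We subdivide these tubes repeatedly.

\emph{One subdivision.} Let $I$ be an interval in $s$ with center $s_I$ and length $l$, and let $\vartheta>0$. To each $(z_0,\zeta_0)\in\vartheta l\Z^{n-2}\times\vartheta\Z^{n-2}$ in the relevant bounded region we attach a child, with $\tilde\ell=l\ell$ and $\tilde\delta=\vartheta\delta$. Its geodesic passes through $(s_I,z_0)$ with slope $\zeta_0$. Up to errors that are $o(1)$ with derivatives, its phase space variables are given by
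$$
\tilde s=\frac{s-s_I}l,\quad \tilde x=\frac x{\vartheta l},\quad \tilde\alpha=\frac\alpha{\vartheta^2},\quad \tilde\zeta=\frac{\zeta-\zeta_0}\vartheta,\quad \tilde z-\tilde s\tilde\zeta=\frac{z-(s-s_I)\zeta-z_0}{\vartheta l},
$$
and $\tilde\kappa(\tilde s)=(l/\vartheta)\kappa(s_I+l\tilde s)$. To see this, note that the Fermi coordinates depend smoothly on $\ell$ and on $(\delta z,\delta z_0,\delta\zeta_0)$. By the first variation formula, $l\tilde s-(s-s_I)$ vanishes to second order in the latter variables. Thus the change of coordinates, and the change of phase in \eqref{ident} multiplied by $h$, are smooth up to $\ell=\delta=0$, where they are given by the Euclidean formulas.

Let $\chi$ denote bump functions equal to $1$ near $0$ whose integer translates sum to $1$, and let $\chi_I$ be a bump function adapted to $I$. The child receives the function $\tilde V=\Op(a)V$, where
$$
a=\chi_I(s)\,\chi\Bigl(\frac x{\vartheta l}\Bigr)\chi\Bigl(\frac\alpha{\vartheta^2}\Bigr)\chi\Bigl(\frac{z-(s-s_I)\zeta-z_0}{\vartheta l}\Bigr)\chi\Bigl(\frac{\zeta-\zeta_0}\vartheta\Bigr).
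$$
This operator is tangential and independent of $x$ near $x=0$, so it preserves both boundary conditions. In the variables of the child,
$$
\tilde h^{-1}[\tilde L,\Op(a)]=\Op(a_0)+\Op(a_1)\tilde hD_{\tilde x}+o(1),
$$
where $|a_0|,|a_1|\le C_d$ and both are supported in $\operatorname{supp}a$. The normal derivative is estimated by integrating by parts and using the equation. The supports have bounded overlap, squared norms scale by $l^{-1}$, and $\tilde h^{-1}\tilde L=lh^{-1}L$. The sharp G\aa rding inequality therefore gives
\begin{equation}\label{children}
\sum_{z_0,\zeta_0}\cN(\tilde V)^2\le C_d\,l^{-1}\|B_IV\|^2+C_d\,l\,\cN(V)^2 .
\end{equation}
Here $B_I$ is a cutoff to $|s-s_I|\lesssim l$, $x\lesssim\vartheta l$, $|\alpha|\lesssim\vartheta^2$, and $C_d$ does not depend on $l$ or $\vartheta$. Pairing $LV$ with a monotone function of $s$ times $V$, and taking imaginary parts, gives the energy estimate $\|B_IV\|^2\le C_d\,l\,\cN(V)^2$. So \eqref{children} is always at most $C_d\cN(V)^2$.

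If the $\chi_I$ sum to $1$ on the support of $V$, then what remains of $V$ after subtracting all the children is non-glancing. We take this remainder to be $V_\cT$.

\emph{Choice of intervals in a general tube.} Let $P$ be the polynomial approximating $\kappa$. The set $\{|P|\le2/Q\}$ consists of at most $d$ intervals $J$. Cover each of them by $O(Q^{1/d})$ intervals of length
$$
l=\max\bigl(Q^{-1},\min(|J|,Q^{-1/d})\bigr),
$$
and take $\vartheta=1/Q$. On the $A$-fold dilates of these intervals $|\kappa|\le C_d/Q$. This follows from the equivalence of norms on polynomials if $|J|\ge1/Q$, and from the Lipschitz bound otherwise. Hence the children satisfy \eqref{tube}. We treat them again as general tubes, and for them
$$
\sum\cN(\tilde V)^2\le C_dQ^{1/d}\cN(V)^2 .
$$

On the rest of the support $|\kappa|\ge1/Q$. There we use intervals of length $l=l_*$, with $\vartheta=l|\kappa(s_I)|$. These children are convex or concave. They satisfy \eqref{tube}, the inequality $\tilde\delta\le\tilde\ell$ following from $|\mathrm{II}|\le\frac14$. The partition of unity $\chi_I$ is formed by taking the intervals in order of decreasing length.

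\emph{Choice of intervals in a concave tube.} Here we cover the support by intervals of length $l=1/Q$, with $\vartheta=l|\kappa(s_I)|$. The children are again concave. By Lemma \ref{morawetz}, $\sum_I\|B_IV\|^2\le CQ^{-1}\cN(V)^2$. Summing \eqref{children} gives $\sum\cN(\tilde V)^2\le C_d\cN(V)^2$.

\emph{Conclusion.} We stop when a tube is convex or has $\mu\le\l^{4\epsilon}$, and let $V_\cT$ be its whole function. Along each branch the step involving $l_*$ occurs at most once, and it costs a fixed constant. Every other step divides $\delta$ by about $Q$, and multiplies the sum of the $\cN^2$ by at most $C_dQ^{1/d}\le\frac14Q^\epsilon$. This proves (2).

The same count bounds the overlap. Indeed, for a suitable $C$ the set in (4) of a child is contained in that of its parent, and at each such step a point lies in at most $C_dQ^{1/d}$ children. Other values of $C$ follow by comparing volumes.
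\end{proof}

Tubes with comparable $\ell$ and $\delta$ are almost orthogonal, in the following sense. If two localized functions have overlapping supports, and the directions of their tubes differ there by much more than $\delta$, then their inner product is negligible. This follows by tangential integration by parts at scale $\delta\ell$, each step gaining $\mu^{-1}$. By (4), each tube therefore interacts with $O(\delta^{-\epsilon})$ others. Also by (4), a point of $\widetilde M$ lies in $O(\delta^{2-n-\epsilon})$ tubes.

\begin{lemma}\label{sum}
Fix the dyadic sizes of $\ell$ and $\delta$. Let $W_\cT(\tau)$ be localized functions on all of $\R^n$, and let $w=\sum_\cT\int e^{-it\tau}w_\cT\,d\tau$. If $p>2$ and $\nu>0$, then
$$
\|w\|_{L^pL^q}\lesssim\delta^c\l^\gamma\Bigl(\sum_\cT\int\cN(W_\cT)^2\,d\tau\Bigr)^{1/2}.
$$
\end{lemma}

\begin{proof}
Almost orthogonality and Lemma \ref{atom} with $r=\ell$ give this bound with $\delta^{-\epsilon}$ in place of $\delta^c$, whenever $\nu\ge0$.

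Next, $\|W\|_\infty\lesssim h^{-(n-1)/2}\cN(W)$. Indeed, the part of $W$ with $|\xi|$ large is $O(h\cN(W))$ in $H^2_h$, by ellipticity. The rest is bounded in $L^\infty_sL^2$ by the energy estimate, since $\partial_\sigma H\approx2$, and we apply Bernstein's inequality. As $\delta\ell h\approx(\l\delta)^{-1}$, the Cauchy--Schwarz inequality in $\tau$ and in the tubes through a point bounds $\|w\|_\infty$ with the constant
\begin{equation}\label{supcount}
\l^{1/2}\delta^{(2-n-\epsilon)/2}(\l\delta)^{(n-1)/2}=\delta^{(1-\epsilon)/2}\l^{n/2}.
\end{equation}
Interpolation completes the proof.
\end{proof}

A non-glancing $V$ has a localized extension $W$ to $\R^n$ with $\cN(W)\lesssim\cN(V)$. The part supported away from $x=0$ is extended by zero. The rest splits microlocally into two parts, where $R\ge c$ and where $R\le-c$. The first is $O(h\cN(V))$ in $H^2_h$ by the elliptic estimate, and we extend it in $H^2_h$. For the second, $L$ is strictly hyperbolic with respect to $x$, and the energy estimate bounds the Cauchy data on $x=0$ by $\cN(V)$. We solve the Cauchy problem into $x<0$ and cut off at a small fixed distance. The same construction applies to $v^0$, which is then handled by Lemma \ref{atom}.

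If $\mu\le\l^{4\epsilon}$, we simply extend $V$ in $H^2_h$. This loses a factor $\mu$, and $\mu\le\delta^{-16\epsilon}$ because $\l\delta^3\le\mu$.

For each dyadic $\delta$ there are $O(\log\delta^{-1})$ dyadic values of $\ell$. Lemma \ref{sum} and Proposition \ref{decomp}(2) thus dispose of all but the convex tubes, for which we may assume $\mu\ge\l^{4\epsilon}$.

\section{Convex tubes}

On a convex tube, $H$ is close to $H_0=\xi^2+x+2\sigma+|\zeta|^2$. We write $\eta=(\alpha,\zeta)$.

\begin{lemma}\label{phases}
On any fixed compact set there are real functions
$$
\varphi(X,\eta)=z\cdot\zeta-\tfrac s2(\alpha+|\zeta|^2)+o(1),\qquad \psi(X,\eta)=x(1+o(1)),
$$
the errors being small with any prescribed number of derivatives, such that $\partial_x\varphi=0$ on $x=0$ and
\begin{equation}\label{eikonal}
H(X,d_X\varphi+\xi\,d_X\psi)=m\,(\xi^2+\psi-\alpha)+e_1+e_2\xi .
\end{equation}
Here $m=1+o(1)$, $e_1$ and $e_2$ are functions of $(X,\eta)$. The functions $e_1,e_2$ vanish where $\alpha\ge\max(\psi,0)$, and they vanish to any prescribed order at $x=0$.
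\end{lemma}

\begin{proof}
These are the phases of \cite{MT}, and the issue is uniformity. If the lemma were false, it would fail along a sequence of symbols tending to $H_0$ in $C^\infty$. A rapidly convergent subsequence lies on a smooth curve of symbols $H_\upsilon$ through $H_0$. So it suffices to construct $\varphi,\psi$ smoothly in $\upsilon$, equal to the model phases at $\upsilon=0$. We regard $\upsilon$ as an additional space variable, and cut off $H_\upsilon-H_0$ for large $|X|$.

For $s\ll0$, the functions $\alpha$ and $\zeta$ on $\{H=0,\ x\ge0\}$ are constant along reflected bicharacteristics. Extend them so as to keep this property. The extensions are smooth along transversally reflected rays.

Near a gliding ray we use Melrose's theorem \cite{Me}, \cite[\S21.4]{Ho}. It states that two transversal hypersurfaces $f_1=0$, $f_2=0$, at a point where $\{f_1,f_2\}=0$ and both $\{f_1,\{f_1,f_2\}\}$ and $\{f_2,\{f_2,f_1\}\}$ are nonzero, are given in suitable local symplectic coordinates by $x_1=0$ and $\xi_1^2+x_1=\xi_2$. Apply it to $x=0$ and $H=0$. An invariant function then has the form $F(x_2-\xi_1,\xi_2,\dots)$, with $\xi_2\ge0$, and has period $2\sqrt{\xi_2}$ in its first argument. Suppose that $F$ is smooth when that argument lies in some interval. Since $\partial_1F$ has mean zero over each period, repeated use of Poincar\'e's inequality shows that it vanishes to infinite order at $\xi_2=0$. Periodic continuation costs only powers of $\xi_2^{-1}$ in each derivative, so $F$ is smooth throughout the chart. Finitely many charts cover the ray, and hence the extensions are smooth.

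Continue the two functions into $x<0$ along bicharacteristics. For fixed $\upsilon$ and $\alpha\ge0$, their level sets are Lagrangian and invariant under reflection. Being close to those of the model, they are parametrized by $(s,z,\xi)$ and project to $X$ with a fold. Take the primitive of the canonical one-form on each level set, normalized as in the model for $s\ll0$. Split it into its even and odd parts under the involution of the fold. By Whitney's lemma on even functions, these parts are $\varphi$ and $\pm\frac23(\alpha-\psi)^{3/2}$, with $\varphi,\psi$ smooth on $\psi\le\alpha$. The eikonal equations for $\varphi\pm\frac23(\alpha-\psi)^{3/2}$ say that $e_1=e_2=0$ there. Invariance under reflection says that, on $x=0$, we have $\partial_x\varphi=0$ and $\psi$ is constant, hence zero.

Finally, extend $\varphi,\psi$ smoothly past the fold and to $\alpha<0$, keeping $\psi=\partial_x\varphi=0$ on $x=0$. The Taylor coefficients of $e_1,e_2$ at $x=0$ vanish for $\alpha\ge0$, so they are divisible by $\alpha$. Adding $x^{j+1}B$ to $\varphi$ changes the coefficient of $x^j$ in $e_2$ by a nonzero multiple of $B$. Adding it to $\psi$ changes that of $e_1$ by a nonzero multiple of $\alpha B$. The coefficients can thus be removed one after another, by corrections supported in $\alpha\le0$.
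\end{proof}

Let $-\omega_k$ be the zeros of $\Ai$ in the Dirichlet case, and of $\Ai'$ in the Neumann case. The operator $\cA=(hD_x)^2+x$ on the half line has eigenvalues $\alpha_k=h^{2/3}\omega_k\approx(hk)^{2/3}$ and normalized eigenfunctions
\begin{equation}\label{airy}
F_k(x)=c_k\,h^{-1/2}\alpha_k^{-1/4}\int e^{i(\xi^3/3+\xi(x-\alpha_k))/h}\,d\xi,\qquad c_k\approx1 .
\end{equation}

Fix the dyadic sizes of $\ell$ and $\delta$, and put $\rho_0=\l^\epsilon\mu^{-1/3}$. Let $\rho$ and $\theta$ range over dyadic multiples of $\rho_0$. Take partitions of unity $\beta_\rho(\xi)$ and $\beta_\theta(\alpha)$, supported where $|\xi|\approx\rho$ and $\alpha\approx\theta^2$. The first pieces are instead supported where $|\xi|\lesssim\rho_0$ and $|\alpha|\lesssim\rho_0^2$. We write $D$ for any factor $O((\delta\rho)^{-C\epsilon})$. If $\rho\approx\rho_0$ then $\delta\rho\le\l^{-1/4}$, so in that case $\l^{C\epsilon}$ is such a factor.

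For $|b|\lesssim1$ and $g=(g_k(\zeta))\in\ell^2L^2$, define
\begin{align*}
\phi(X,\xi,\eta)&=\varphi(X,\alpha+b,\zeta)+\xi\psi(X,\alpha+b,\zeta)+\tfrac13\xi^3-\alpha\xi,\\
S^b_{\rho,\theta}\,g(X)&=h^{-\frac{n-1}2}\theta^{-\frac12}\sum_k\iint \Bigl[e^{i\phi/h}a\,\beta_\rho(\xi)\beta_\theta(\alpha)\Bigr]_{\alpha=\alpha_k}g_k(\zeta)\,d\xi\,d\zeta ,
\end{align*}
where $a(X,\xi,\eta)$ is uniformly smooth and compactly supported.

\begin{proposition}\label{expand}
Let $V$ be a localized function on a convex tube, satisfying the boundary condition. Then on $x>0$,
$$
V=W+\sum_{\rho\lesssim\theta\lesssim1}\mu^{1/2}\int S^b_{\rho,\theta}\,g^b_\theta\,db,
$$
where $W$ is localized, $\|W\|_{H^2_h}\lesssim h\,\cN(V)$, and $\int\langle\mu b\rangle^2\|g^b_\theta\|^2\,db\le D\,\cN(V)^2$.
\end{proposition}

\begin{proof}
Normalize $\cN(V)=1$. The odd or even extension $V^e$ satisfies $((hD_x)^2+R(|x|))V^e=O(h)$. Let $V_1=\chi(hD_x)V^e$, with $\chi$ even and equal to $1$ on a large interval. Since $R(|x|)$ is Lipschitz in $x$, its commutator with $\chi(hD_x)$ is $O(h)$. By ellipticity, $V^e-V_1=O(h)$ in $H^2_h$. Moreover, $V_1$ satisfies the boundary condition, has bounded frequencies in all variables, and $LV_1=O(h)$ in every $H^j_h(x>0)$.

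For $F=F(x,\eta)$, let $\hat F$ be its unitary semiclassical Fourier transform in $x$, and set
$$
\cE_aF(X)=(2\pi h)^{-n/2}\iint e^{i(\varphi+\xi\psi)/h}a(X,\xi,\eta)\hat F(\xi,\eta)\,d\xi\,d\eta .
$$
We suppress cutoffs to large compact sets in $X$ and $\eta$. On functions with bounded frequencies, this is an $L^2$ bounded Fourier integral operator.

If $a$ is a polynomial in $\xi$, then $\cE_aF$ involves only the derivatives of $F$ at the point $\psi(X,\eta)$, which has the same sign as $x$. So $\cE_a$ and $\cE_a^*$ act on restrictions to $x>0$. If $a$ is independent of $\xi$, they are bounded on $L^2(x>0)$ for inputs with bounded frequencies, up to negligible errors. Indeed, in the variable $\log x$ such inputs still have bounded frequencies, and the phase becomes $\varphi+\xi(\log x+\log(\psi/x))$. For bounded $\xi$ this has a uniformly nondegenerate mixed Hessian and bounded higher derivatives.

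Let $w=\cE_m^*V_1$. Split $e_1+e_2\xi=e^++e^-$ into its parts supported in $\pm x\ge0$. By Lemma \ref{phases}, $e^+$ is the product of the left side of \eqref{eikonal} and a symbol $a$ supported in $x\ge0$. Hence
$$
(\cA-\alpha)w=\cE_1^*LV_1-\cE_a^*LV_1-\cE_{e^-}^*V_1+O(h).
$$
On $x>0$ the third term vanishes, and the first two are controlled by $LV_1|_{x>0}$. Thus $(\cA-\alpha)w=O(h)$ in every $H^j_h(x>0)$.

The value $w(x,\eta)$ is an integral of $e^{-i\varphi/h}mV_1/\partial_x\psi$ over the hypersurface $\psi=x$. So $w(0,\eta)=0$ in the Dirichlet case. In the Neumann case, $\partial_x\varphi=0$ on the boundary gives
$$
\|hD_xw(0,\cdot)\|\lesssim h\|V_1|_{x=0}\|\lesssim h^{1/2}.
$$
Subtracting $x\chi(x/h)\partial_xw(0,\eta)$, which is $O(h)$ in $H^j_h$, then restores the boundary condition.

Expand the resulting function as $\sum_kw_k(\eta)F_k$. Then
\begin{equation}\label{modul}
\sum_k\int\bigl\langle(\alpha-\alpha_k)/h\bigr\rangle^2|w_k(\eta)|^2\,d\eta\lesssim1 .
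\end{equation}
Let $w^\sharp$ be the sum over $\alpha_k\le C$, where $C$ is larger than all relevant $\alpha$, and define it on the whole line by \eqref{airy}. By \eqref{modul} and the differential equation, $w-w^\sharp=O(h)$ in every $H^j_h(x>0)$.

Now let $a'=m^{-1}|\det\partial_X\partial_{\xi,\eta}(\varphi+\xi\psi)|$. The composition formula gives $V_1=\cE_{a'}w+O(h)$. On the relevant compact set $a'$ is a polynomial in $\xi$. Therefore $V=\cE_{a'}w^\sharp+O(h)$ in $H^2_h(x>0)$.

It remains to insert \eqref{airy} and the partitions of unity, and to substitute $\alpha=\alpha_k+b$. The terms with $\rho\gg\theta$ are negligible on $x>0$, by integration by parts in $\xi$. Up to bounded factors, $g^b_\theta$ has components $\theta^{1/2}\alpha_k^{-1/4}w_k(\alpha_k+b,\zeta)$, and the bound for it follows from \eqref{modul}.
\end{proof}

The terms $W$ are extended in $H^2_h$ and handled by Lemma \ref{sum}. For fixed $b,\rho,\theta$, define
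$$
\bS g=\sum_\cT\int e^{-it\tau}\chi(\tau/\l)\,(\delta\ell)^{-\frac{n-1}2}e^{i\tau\ell s}\,S^b_{\rho,\theta}\,g_\cT(\tau)\,d\tau,
$$
as a function on $\R\times\widetilde M$. Here $\chi\in C_c^\infty(0,\infty)$, and $g$ is square integrable in $(\cT,\tau,k,\zeta)$. We shall prove that, for pairs satisfying \eqref{range} and \eqref{cases},
\begin{equation}\label{goal}
\|\bS g\|_{L^pL^q}\lesssim\langle\mu b\rangle^{\frac12-c}(\delta\rho)^c\l^\gamma\|g\| .
\end{equation}
This implies Theorem \ref{main}. The integral in $b$ is estimated by the Cauchy--Schwarz inequality, and the factor $(\delta\rho)^c$ permits summation over $\theta,\rho,\ell$ and $\delta$.

\section{Estimates for sums of gallery modes}

For one tube and fixed $\tau$, write $S=S^b_{\rho,\theta}$. The kernel of $SS^*$ is
\begin{equation}\label{kernel}
K(X,X')=h^{1-n}\theta^{-1}\sum_k\int\bigl[e^{i\Phi/h}\mathsf a\bigr]_{\alpha=\alpha_k}\,d\xi\,d\xi'\,d\zeta,
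\end{equation}
where $\Phi=\phi(X,\xi,\eta)-\phi(X',\xi',\eta)$ and $\mathsf a$ is the product of the amplitudes and cutoffs. The tube contributes to $\bS\bS^*$ a constant multiple of the kernel
$$
(\delta\ell)^{1-n}\int e^{iY/h}K\,\chi^2(\tau/\l)\,d\tau,\qquad\text{where}\quad t-t'=\ell(s-s')-\delta^2\ell Y .
$$
Integrating by parts in $\xi$ and $\xi'$, then in $\zeta$, and then in $\tau$, shows that this is negligible unless
\begin{equation}\label{local}
|x|+|x'|\lesssim\theta^2,\qquad |z-z'|+|Y|\lesssim|s-s'|+\theta .
\end{equation}
For the last step, note that $|\Phi|+|\alpha\partial_\alpha\Phi|\lesssim|X-X'|+\theta^3$.

There is a classical symbol $\Theta(\omega)=\frac43\omega^{3/2}+\text{const}+O(\omega^{-3/2})$ such that $\Theta(\omega_k)=2\pi k$ for large $k$; see \cite[Ch.~11]{Ol}. If $\theta>\rho_0$, Poisson summation gives $K=\sum_{N\in\Z}K_N$, where
\begin{equation}\label{poisson}
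K_N=h^{-n}\int e^{i\Phi_N/h}\,\mathsf a\,m_0(\alpha)\,d\xi\,d\xi'\,d\eta,\qquad \Phi_N=\Phi+hN\Theta(h^{-2/3}\alpha),
\end{equation}
and $m_0$ is a bounded symbol on the scale $\theta^2$. Since
$$
\partial_\alpha\Phi_N=-\tfrac12(s-s')+2N\sqrt\alpha\,(1+o(1))+o(|X-X'|)+O(\rho),
$$
the term $K_N$ is negligible, and rapidly decreasing in $N$, unless
\begin{equation}\label{count}
(|N|+1)\theta\approx|s-s'|+\theta .
\end{equation}
The localization \eqref{local} also holds for each $K_N$.

Let $\cU:L^2(d\xi\,d\eta)\to L^2(dX)$ be the bounded operator with kernel $h^{-n/2}e^{i\phi/h}a$. Then
\begin{equation}\label{factor}
K_N=\cU\,e^{iN\Theta}\,\Pi\,\cU^*,
\end{equation}
where $\Pi$ acts in $\xi$ with the kernel $m_0\beta_\theta^2(\alpha)\beta_\rho(\xi)\beta_\rho(\xi')$. In particular, $K_N$ has norm $O(\rho)$ on $L^2$.

\begin{lemma}\label{short}
Let $I$ be a time interval of length $\ell\theta$, and let $\|g\|=1$. If $p>2$ and $\nu\ge0$, then
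\begin{align}
\|\bS g\|_{L^2(I\times\widetilde M)}&\le D(\ell\rho)^{1/2},\label{s1}\\
\|\bS g\|_{L^pL^q(I\times\widetilde M)}&\le D\langle\mu b\rangle^{1/2}\l^\gamma,\label{s2}\\
\|\bS g\|_{L^\infty}&\le D(\delta\rho)^{1/2}\l^{n/2}.\label{s3}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{s1}, almost orthogonality reduces us to one tube. By \eqref{local}, only $|s-s'|\lesssim\theta$ contributes to the kernel on $I\times I$. So it suffices to show that $K$ has norm at most $D\rho$ between nearby intervals in $s$ of length $\theta$. If $\theta>\rho_0$, this follows from \eqref{count} and \eqref{factor}. If $\theta=\rho_0$, there are only $O(\l^{3\epsilon})$ values of $k$, and for fixed $s$ each of them gives a bounded operator into $L^2(dx\,dz)$.

When $b=0$, \eqref{eikonal} shows that $H(X,d_X\phi)$ vanishes where $\partial_\xi\phi=0$. In general, $H(X,d_X\phi)$ is therefore a smooth multiple of $\partial_\xi\phi$, plus $O(|b|)$. After an integration by parts in $\xi$, the operator $LS$ is thus $h/\rho+|b|$ times a sum of operators of the same form as $S$. These also satisfy \eqref{s1}. Multiply $\bS g$ by a band-limited Schwartz function adapted to $I$, and apply Lemma \ref{atom} with $r=\ell(\rho^{-1}+\mu|b|)^{-1}$. This gives \eqref{s2}.

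For fixed $X$ and $\zeta$, the integral in $\xi$ defining $S$ is at most $D(h/\rho)^{1/2}$. This follows from van der Corput's lemma, or trivially if $\rho=\rho_0$. It is negligible unless $|\alpha_k-\psi|\lesssim\rho^2$, which holds for $O(\rho^2\theta/h)$ values of $k$. Hence $\|Sg\|_\infty\le D\rho^{1/2}h^{-(n-1)/2}\|g\|$, and \eqref{s3} follows as in \eqref{supcount}.
\end{proof}

Make a Whitney decomposition of the $(t,t')$ plane into squares $I\times I'$ of side $\ell T$, where $T\ge C_1\theta$ and $C_1$ is a large constant. Since $p\ge2$, the sum of the blocks $1_I\bS\bS^*1_{I'}$ of a given size is bounded by the largest of their norms. For the squares along the diagonal, interpolation between \eqref{s2} and \eqref{s3} gives the bound required by \eqref{goal}.

For the other squares $\operatorname{dist}(I,I')\approx\ell T$. By \eqref{local} we may assume that $|s-s'|\approx T\lesssim1$. Put
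$$
\Gamma=\l\ell T,\qquad N_0=T/\theta,\qquad r=\theta^2/T,\qquad \Lambda=\mu r^3 .
$$
Since $T\ge\mu^{-1/3}$ and $\l\ell^3\ge\mu\ge1$, we have
\begin{equation}\label{param}
\Gamma\ge\l^{1/3},\qquad N_0^6\Lambda=\mu T^3\lesssim\Gamma .
\end{equation}
There are $O(\log\l)$ values of $T$. It therefore suffices to prove that
\begin{equation}\label{block}
\|1_I\bS\bS^*1_{I'}\|_{L^{p'}L^{q'}\to L^pL^q}\lessapprox\langle\mu b\rangle^{1-c}\,\Gamma^{-c}\l^{2\gamma}.
\end{equation}

Say that an operator on the block has \emph{type} $(B,\varpi)$ if its kernel is $\lessapprox B\l^n\Gamma^{-(n-1)/2}$ and its norm on $L^2$ is $\lessapprox\varpi\ell T$. For $p\le q$, interpolation and H\"older's inequality in time then bound its norm in \eqref{block} by
\begin{equation}\label{type}
\l^{C\epsilon}\,\l^{2\gamma}\,\Gamma^{-2\nu}B^{1-2/q}\varpi^{2/q}.
\end{equation}

\begin{proposition}\label{kernels}
Let $C_2$, and then $C_1$, be sufficiently large.
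\begin{enumerate}
\item[(i)] If $\rho\ge C_2r$, the block has type $(\theta/\rho,\,\rho/\theta)$.
\item[(ii)] If $\rho\le C_2r$, the block is a sum of operators of types $(2^{2j/3}N_0,\,2^{-j}/N_0)$, over $1\le2^j\lesssim\Lambda^{3/8}$.
\end{enumerate}
\end{proposition}

We prove this in the next section, and first deduce \eqref{block}. In case (i),
$$
1\lesssim\theta/\rho\lesssim(T/\rho)^{1/2}\lesssim\Gamma^{1/6}.
$$
In case (ii) the whole block satisfies the pointwise bound with $B=N_0\Lambda^{1/4}\lesssim\Gamma^{1/4}$. So in both cases
\begin{equation}\label{weak}
\text{the kernel of the block is }\lessapprox\l^n\Gamma^{-1/4}.
\end{equation}

\emph{The case $n\ge3$, $q\le7$.} In case (i), $B^{1-2/q}\varpi^{2/q}\lesssim\Gamma^{\frac16(1-4/q)_+}$ for every $q$. In case (ii) the same quantity is
$$
N_0^{1-4/q}\,2^{\frac{2j}3(1-5/q)}\lesssim N_0^{1-4/q}\Lambda^{\frac14(1-5/q)_+}\lesssim\Gamma^{\frac16(1-4/q)_+}.
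$$
The last step uses \eqref{param} and $q\le7$. Condition \eqref{range} says that $2\nu>\frac16(1-\frac4q)_+$, so \eqref{block} follows from \eqref{type}.

\emph{The case $n=3$, $q=\infty$, $p>\frac{12}5$.} Case (i) has just been treated. In case (ii), summing \eqref{s2} over $N_0$ subintervals bounds the block by
\begin{equation}\label{linear}
\l^{C\epsilon}\langle\mu b\rangle N_0^{2/p_0}\l^{2\gamma(p_0,\infty)}
\end{equation}
for the pair $(p_0,\infty)$, whenever $p_0>2$. Take $p_0=2+\epsilon$ and interpolate with the pointwise bound. At $p=\frac{12}5$ this gives
$$
\l^{C\epsilon}\langle\mu b\rangle^{\frac56+C\epsilon}\bigl(N_0^6\Lambda^{1/4}/\Gamma\bigr)^{1/6}\l^{2\gamma}\lessapprox\langle\mu b\rangle^{5/6}\l^{2\gamma}.
$$
A further interpolation with \eqref{weak} gives \eqref{block} for $p>\frac{12}5$.

\emph{The case $n=2$, $q=\infty$, $p>5$.} By \eqref{weak} it is enough to bound the block by $\l^{C\epsilon}\langle\mu b\rangle^{4/5}\l^{2\gamma}$ at $p=5$. Now \eqref{linear} holds with $p_0=4$. Interpolation with the pointwise bound gives the desired estimate, multiplied by $(N_0^2B\Gamma^{-1/2})^{1/5}$. By \eqref{param}, this factor is bounded in case (ii). It is also bounded in case (i) if $\rho\theta\ge(T/\mu)^{1/2}$, since then $N_0^2B=T^2/(\rho\theta)$.

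There remains case (i) with $\rho\theta\le(T/\mu)^{1/2}$. Since $\partial_x\varphi=O(|x|)$ and $\theta^2\lesssim\rho$, we have $\partial_x\phi=O(\rho)$. So $\bS g$ has normal frequency $O(\delta\rho\l)$. Apply Bernstein's inequality on both sides, and \eqref{type} with $p=q=5$, where $2\nu=-\frac1{10}$. Up to $\l^{C\epsilon}$, the resulting bound is
$$
\l^{2\gamma}(\delta\rho)^{2/5}\,\Gamma^{1/10}(\theta/\rho)^{1/5}=\l^{2\gamma}\bigl(\delta\rho\theta(\mu T)^{1/2}\bigr)^{1/5}\lesssim\l^{2\gamma}.
$$
This proves \eqref{block} in all cases.

\section{Kernel estimates}

We now prove Proposition \ref{kernels}. In this section $o(1)$ also includes terms that are small when $C_1$ is large, such as $\theta$ and $1/N_0$.

We may assume that $|s-s'|\approx T$, $|z-z'|\lesssim T$ and $|x|+|x'|\lesssim\theta^2$. Two points related in this way determine the direction of the tube to within $O(\delta)$. So only $O(\delta^{-\epsilon})$ tubes contribute to the kernel at a given pair of points. The $L^2$ bounds are summed by almost orthogonality. We may therefore consider a single tube. The pointwise bound in the definition of type then reads
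\begin{equation}\label{point}
\Bigl|\l^{-1}\int e^{iY/h}K\chi^2(\tau/\l)\,d\tau\Bigr|\lessapprox B\,(hT)^{-(n-1)/2}.
\end{equation}

We first apply stationary phase in $\zeta$. The Hessian is $-(s-s')\,\mathrm{Id}+o(T)$, and all higher derivatives are $O(T)$. This produces the factor $(h/T)^{(n-2)/2}$. Since $\psi$ is divisible by $x$, it replaces $\Phi$ by
\begin{equation}\label{reduced}
\Psi=\tfrac13(\xi^3-\xi'^3)-\alpha(\xi-\xi')+T\,G\Bigl(\alpha,\frac{\xi x}T,\frac{\xi'x'}T\Bigr).
\end{equation}
Here $G$ depends on $X,X'$, and differs by $o(1)$, with derivatives, from an affine function with gradient $(-\frac{s-s'}{2T},1,-1)$. In particular,
\begin{equation}\label{hess}
|\Psi_\alpha|\approx T,\quad \Psi_{\alpha\alpha}=o(T),\quad \Psi_{\alpha\xi},\Psi_{\alpha\xi'}=O(1),
\end{equation}
and the last term of \eqref{reduced} contributes $O(\theta^2r)$ to the Hessian in $(\xi,\xi')$.

\subsection*{Proof of (i)}
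The $L^2$ bound follows by summing \eqref{s1} over $N_0$ subintervals. For \eqref{point} we treat each $k$ in \eqref{kernel} separately.

Suppose that $\rho>\rho_0$. The Hessian of $\Psi$ in $(\xi,\xi')$ has eigenvalues of size $\rho$, and $\rho^3/h\gtrsim\l^{3\epsilon}$. Stationary phase gives the factor $h/\rho$ and a phase $\Psi_1(\alpha)$. The new amplitude is smooth on the scale $\rho^2$ and supported in an interval of length $O(\rho^2)$. By \eqref{hess},
$$
|\Psi_1'|\approx T,\qquad \Psi_1''=o(T)+O(1/\rho).
$$
If $\rho=\rho_0$, we instead freeze $\xi,\xi'$ and take $\Psi_1=\Psi$. The integration in $\xi,\xi'$ then costs $\rho^2\lessapprox h/\rho$.

Since $\alpha_k=h^{2/3}\omega_k$ and $h^{-1}$ is proportional to $\tau$,
$$
\tau^2\partial_\tau^2\,\frac{Y+\Psi_1(\alpha_k)}h=-\frac{2\alpha_k}{9h}\bigl(\Psi_1'-2\alpha_k\Psi_1''\bigr).
$$
This has size $\alpha_kT/h$, because $\theta^2/\rho\le T/C_2$. By van der Corput's lemma, the average in $\tau$ gains $(h/\alpha_kT)^{1/2}$. Finally, $\sum_k\alpha_k^{-1/2}\lesssim\theta^2/h$. So the left side of \eqref{point} is
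$$
\lessapprox h^{1-n}\theta^{-1}\Bigl(\frac hT\Bigr)^{\frac{n-1}2}\,\frac h\rho\,\frac{\theta^2}h=\frac\theta\rho\,(hT)^{-\frac{n-1}2}.
$$

\subsection*{Proof of (ii)}
Here $\rho_0\le\rho\lesssim r\ll\theta$ and $\Lambda\gtrsim\l^{3\epsilon}$. We work at fixed $\tau$ and use \eqref{poisson}. By \eqref{count}, only $|N|\approx N_0$ contributes to the block.

\emph{Normal form.} Fix $X,X'$. Integration by parts in $\xi$ confines $\alpha$ to an interval $|\alpha-\alpha_0|\lesssim r^2$, with $\alpha_0\approx\theta^2$ independent of $N$. Put $\xi=r\tilde\xi$, $\xi'=r\tilde\xi'$ and $\alpha=\alpha_0+r^2\tilde\alpha$. By \eqref{reduced}, the phase $\Psi+hN\Theta$, divided by $r^3$, equals
\begin{equation}\label{model}
\tfrac13(\tilde\xi^3-\tilde\xi'^3)-\tilde\alpha(\tilde\xi-\tilde\xi')+\tfrac12\varkappa\tilde\alpha^2+\text{affine}+o(1),
\end{equation}
where $\varkappa=Nr\alpha_0^{-1/2}$ and $|\varkappa|\approx1$. The large parameter is $r^3/h\approx\Lambda$. The integral is negligible unless the linear coefficients are bounded. The coefficient of $\tilde\alpha$ changes by about $\theta/r$ when $N$ changes by $1$. Hence only $O(1)$ values of $N$ contribute at $(X,X')$.

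Let $E=1-2\varkappa\tilde\xi$ and $E'=1+2\varkappa\tilde\xi'$. The Hessian determinant of \eqref{model} is $J_0/\varkappa+o(1)$, where
$$
J_0=EE'-1 .
$$
Where $|J_0|\ge c$, stationary phase bounds the integral in the scaled variables by $\Lambda^{-3/2}$.

Where $J_0$ is small, $|E|\approx|E'|\approx1$. The Hessian in $(\tilde\alpha,\tilde\xi)$ has determinant $-E+o(1)$, so stationary phase in these two variables gives a factor $\Lambda^{-1}$ and a phase $\Psi_2(\tilde\xi')$. The function $\Psi_2''$ is a nonvanishing multiple of the full Hessian determinant. For the model phase, the critical points in $(\tilde\alpha,\tilde\xi)$ satisfy $E'=c_0-E^2/2$ for a constant $c_0$, so that $J_0=-\frac12E^3+c_0E-1$. This cubic has no triple root, since its roots have sum zero and nonzero product. By compactness,
\begin{equation}\label{finite}
|\Psi_2''|+|\Psi_2'''|+|\Psi_2''''|\gtrsim1 .
\end{equation}
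Van der Corput's lemma therefore bounds the remaining integral by $\Lambda^{-1/4}$. This is the swallowtail bound of \cite{ILP1}. Since
\begin{equation}\label{size}
h^{-n}(h/T)^{\frac{n-2}2}r^4\Lambda^{-3/2}\approx N_0(hT)^{-\frac{n-1}2},
\end{equation}
we obtain \eqref{point} with $B=N_0\Lambda^{1/4}$.

\emph{Decomposition by distance to the conjugate points.} Let $J$ be the Hessian determinant of $r^{-3}\Phi_N$ in the variables $(\alpha/r^2,\ \xi/r,\ \xi'/r,\ (T/r^3)^{1/2}\zeta)$, multiplied by $Nr\alpha^{-1/2}(T/(s'-s))^{n-2}$. We express it as a function of $(\xi,\xi',w,\eta)$, by evaluating it at the points $X',X$ determined by
\begin{equation}\label{points}
\partial_{\xi'}\phi(X',\xi',\eta)=0,\qquad \partial_\eta\phi(X',\xi',\eta)=w,\qquad \partial_\xi\Phi_N=\partial_\eta\Phi_N=0 .
\end{equation}
Here $w$ may be restricted to a fixed compact set. These points satisfy $|s-s'|\approx T$, $|z-z'|\lesssim T$ and $|x|+|x'|\lesssim\theta^2$.

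Consider the scaled variables
\begin{equation}\label{scaled}
\xi/r,\quad \xi'/r,\quad w/r,\quad \zeta/r,\quad \alpha/r^2 .
\end{equation}
The derivatives of $X,X'$ in these variables are $O(r)$, and those of $x,x'$ are $O(\theta^2)$. The mixed entries of the scaled Hessian that involve $\zeta$ are $O(\theta)$. It follows that $J=J_0+o(1)$, together with its derivatives in the variables \eqref{scaled}, where now $\varkappa=Nr\alpha^{-1/2}$. In particular,
\begin{equation}\label{simple}
|\partial_{\tilde\xi}J|\approx|\partial_{\tilde\xi'}J|\approx1\quad\text{where $J$ is small}.
\end{equation}

Let $\beta_j(J)$ be a partition of unity with $|J|\approx2^{-j}$. The first piece covers $|J|\gtrsim1$, and the last covers $|J|\lesssim2^{-j}\approx\Lambda^{-3/8}$. Define $K_{N,j}$ by composing the kernel of $\Pi$ in \eqref{factor}, for each $(\xi,\xi')$, with the pseudodifferential operator in $\eta$ that has symbol $\beta_j(J)$, where $w=-hD_\eta$. The symbol is smooth on the scale $2^{-j}$ in the variables \eqref{scaled}. It lies in a good calculus, because $2^{-2j}r^3/h\gtrsim\Lambda^{1/4}$.

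View this symbol as a function of $(w,\eta)$ with values in operators $L^2_{\xi'}\to L^2_\xi$. By \eqref{simple} and Schur's test it has norm $O(2^{-j}r)$, with corresponding bounds on its derivatives. The Calder\'on--Vaillancourt theorem, in its Hilbert space valued form, gives $\|K_{N,j}\|\lesssim2^{-j}r$. Summing over $|N|\approx N_0$ gives $2^{-j}T/N_0$, which is the required $L^2$ bound.

\emph{Pointwise bounds for the pieces.} Apply the pseudodifferential operator to the kernel of $\cU^*$. This shows that $K_{N,j}$ has the form \eqref{poisson}, with an additional factor in the amplitude. That factor satisfies the same estimates as $\beta_j(J)$ evaluated at $w=\partial_\eta\phi(X',\xi',\eta)$, and has the same support. In the variables of \eqref{model}, the amplitude is now smooth on the scale $\min(2^{-j},\rho/r)\gtrsim\Lambda^{-3/8}$. All the localizations and stationary phase arguments above therefore remain valid. For bounded $j$ they give $B=N_0$.

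Let $j$ be large, but not the last index. We must estimate $\int e^{i\Lambda\Psi_2}a_j\,d\tilde\xi'$. On the curve of integration, all the equations \eqref{points} hold except the first, which fails by $O(r^2|\Psi_2'|)$. So $J$ differs by $O(|\Psi_2'|)$ from a nonvanishing multiple of $\Psi_2''$. On the support of $a_j$ we thus have $|\Psi_2''|\lesssim2^{-j}+|\Psi_2'|$, and $|\Psi_2''|\approx2^{-j}$ where $|\Psi_2'|\ll2^{-j}$. Set
$$
\vartheta=\Lambda^\epsilon\max\bigl((2^j\Lambda)^{-1/2},\,2^j\Lambda^{-1}\bigr),\qquad\text{so that}\quad \Lambda^{\epsilon-2/3}\le\vartheta\ll2^{-j}.
$$
The region $|\Psi_2'|\ge\vartheta$ is negligible. Indeed, each integration by parts there gains
$$
(\Lambda\vartheta)^{-1}\max\bigl(2^j,\ r/\rho,\ 2^{-j}\vartheta^{-1},\ \vartheta^{-1/2}\bigr)\lesssim\Lambda^{-\epsilon},
$$
where we use $r/\rho\le\Lambda^{1/3}$. By \eqref{finite}, $\Psi_2'$ has boundedly many intervals of monotonicity on which $|\Psi_2''|\gtrsim2^{-j}$ somewhere and the rest of the support lies. More precisely, \eqref{finite} and Rolle's theorem bound the number of solutions of each equation $\Psi_2''=\text{const}$ near zero, so the set $\{|\Psi_2''|\approx2^{-j}\}$ consists of $O(1)$ intervals. The rest of the support therefore has measure
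$$
\lesssim2^j\vartheta\lessapprox\Lambda^{-1/2}\bigl(2^{j/2}+2^{2j}\Lambda^{-1/2}\bigr)\lesssim\Lambda^{-1/2}\,2^{2j/3}.
$$
By \eqref{size}, this gives \eqref{point} with $B=2^{2j/3}N_0$.

The last piece is $K_N$ minus the sum of the others. It therefore satisfies \eqref{point} with $B=N_0\Lambda^{1/4}\approx2^{2j/3}N_0$. This completes the proof of Proposition \ref{kernels}, and of Theorem \ref{main}. \qed

\section{Counterexamples}

We prove Theorem \ref{counter}. Up to a first order term, $\Delta=\partial_x^2+(1+x)\Delta_y$. For $\eta\in\Z^{n-1}$, put $\tau=(|\eta|^2+\omega_k|\eta|^{4/3})^{1/2}$. We consider
$$
u=\chi_1(t)\chi_2(x)\sum_{(k,\eta)\in\mathcal F}e^{i(t\tau+y\cdot\eta)}\Ai\bigl(|\eta|^{2/3}x-\omega_k\bigr).
$$
Here $\chi_1$ is a band-limited Schwartz function that does not vanish on $[0,1]$, and $\chi_2$ is a cutoff to a neighborhood of $x=0$. On the finite set $\mathcal F$ we shall have $|\eta|\approx\l$ and $\omega_k\approx a\l^{2/3}$, where
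$$
a=\l^{-1/3}\quad(n=2),\qquad a=\l^{-4/9}\quad(n\ge3).
$$
If \eqref{stz} holds, then the proof of Lemma \ref{atom} applies on $M$ itself, with $r=1$. By orthogonality of the modes, it gives
\begin{equation}\label{test}
\|u\|_{L^pL^q}\lesssim\l^\gamma\bigl(\#\mathcal F\cdot\l^{-1/3}a^{1/2}\bigr)^{1/2}.
\end{equation}

Recall that $\omega_k=(\frac{3\pi}2\tilde k)^{2/3}+O(k^{-4/3})$, where $\tilde k=k-\frac14$ in the Dirichlet case and $\tilde k=k-\frac34$ in the Neumann case \cite{Ol}. Put $\varkappa=\frac2{3\pi}a^{3/2}$ and $j=\tilde k-\varkappa\eta_1$, and write $\eta=(\eta_1,\eta')$. With $c$ small, we require on $\mathcal F$ that
$$
\l\le\eta_1\le2\l,\qquad |j|\le c\,a^{1/2}\l^{1/3},\qquad |\eta'|\lesssim\l^{5/9}.
$$
Then $\omega_k=a|\eta|^{2/3}+O(c)$. So all the Airy factors are at least $\frac12\Ai(0)$ when $|x-a|\le c\l^{-2/3}$.

Expanding $\eta_1\bigl(1+a(1+j/\varkappa\eta_1)^{2/3}\bigr)^{1/2}$ in $j$, we find that as $\l\to\infty$,
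\begin{equation}\label{disp}
\tau=A_0\eta_1+A_1j+\frac{|\eta'|^2-A_2^2j^2}{2\eta_1}+o(1).
\end{equation}
The positive constants $A_1\approx a^{-1/2}$ and $A_2\approx a^{-1}$, and $A_0$, do not depend on $(k,\eta)$. The cubic remainder is $O(a^{-2}\l^{-1})$, and the error from the zeros $\omega_k$ is of the same order.

If $n=2$, the fraction in \eqref{disp} is $O(c)$. If $n\ge3$ it can be much larger, but its two terms have opposite signs. We make it $O(c)$ by requiring further that
$$
|\eta_2-A_2j|\le c\l^{4/9},\qquad |\eta_i|\le c\l^{1/2}\quad(i\ge3).
$$
This defines $\mathcal F$.

For $t\in[0,1]$, write $A_1t=2\pi N+t'$ with $N\in\Z$ and $|t'|\le\pi$. Modulo $2\pi$ and a function of $t$ alone,
$$
t\tau+y\cdot\eta=\eta_1(y_1+A_0t-2\pi N\varkappa)+jt'+y'\cdot\eta'+O(c).
$$
The first term is $O(c)$ when $y_1$ lies in an interval of length $c\l^{-1}$.

Let $n=2$. The term $jt'$ is $O(c)$ when $|t'|\le\l^{-1/6}$, which holds for a set of times of measure $\approx\l^{-1/6}$. At these times $|u|\gtrsim\#\mathcal F\approx\l^{7/6}$ on a set of measure $\approx\l^{-5/3}$. So \eqref{test} forces
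$$
\frac56-\frac5{3q}-\frac1{6p}\le1-\frac2q-\frac1p,
$$
which is $\frac5p+\frac2q\le1$.

Let $n\ge3$. Now $jt'$ can be cancelled at every time, since
$$
jt'+y_2\eta_2=j(t'+A_2y_2)+y_2(\eta_2-A_2j).
$$
This is $O(c)$ when $|y_2+t'/A_2|\le\l^{-5/9}$. We also take $|y_i|\le\l^{-1/2}$ for $i\ge3$. Then for every $t\in[0,1]$ we have $|u|\gtrsim\#\mathcal F\approx\l^{\frac{14}9+\frac{n-3}2}$ on a set of measure $\approx\l^{-\frac{20}9-\frac{n-3}2}$. So \eqref{test} forces
$$
\frac{19}{18}+\frac{n-3}4-\frac1q\Bigl(\frac{20}9+\frac{n-3}2\Bigr)\le\frac n2-\frac nq-\frac1p,
$$
which is $\nu\ge\frac29(\frac14-\frac1q)$. \qed

\end{document}
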